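# The computational transition beyond two spins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partition function of any primitive spin system is NP-hard to approximate on Δ-regular graphs whenever its dominant phases on the Δ-regular tree all break translation invariance. This holds for an exponential approximation factor and for any prescribed girth, and it needs no other information about the phases. In particular, the antiferromagnetic q-state Potts model with edge weight B is hard whenever Δ exceeds the tree uniqueness threshold q/(1−B). This includes counting q-colourings for all 3 ≤ q < Δ, and it settles the case of odd q, open since 2013. We also prove that Glauber dynamics mixes rapidly on every graph of maximum degree Δ ≤ q/(1−B) − 5q. Thus, for every q, the critical degree for computation on general graphs agrees with the uniqueness threshold up to an additive constant independent of the temperature.

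## 1. Introduction

A *spin system* is a fixed symmetric nonnegative $q\times q$ matrix $A$. Its partition function on a graph $G=(V,E)$ is
$$Z_A(G)=\sum_{\sigma\in[q]^V}\prod_{uv\in E}A_{\sigma_u\sigma_v}.$$
On regular graphs, external fields can be absorbed into $A$. We call $A$ *primitive* if some power of $A$ has only positive entries.

The *antiferromagnetic Potts model* has $A_{ii}=B\in[0,1)$ and $A_{ij}=1$ for $i\ne j$. At $B=0$ it counts proper colourings. Put
$$\Delta_c=\frac{q}{1-B}.$$
The model has a unique Gibbs measure on the $\Delta$-regular tree exactly when $\Delta\le\Delta_c$, apart from the exceptional case $B=0$, $\Delta=q$ [17]. It is widely conjectured that this is also the threshold for approximate counting on graphs of maximum degree $\Delta$.

### Previous results

**Two spins.** For the hard-core and antiferromagnetic Ising models the corresponding statement is known. The algorithms are due to Weitz [16] and Sinclair, Srivastava and Thurley [12]. Hardness is due to Sly [13], Sly and Sun [14], and Galanis, Štefankovič and Vigoda [6]. The critical point is treated in [2].

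**Hardness for more spins.** The best general result is due to Galanis, Štefankovič and Vigoda [7]. They prove hardness on triangle-free regular graphs, for primitive $A$, under four assumptions:

1. No dominant phase is translation invariant.
2. The system is antiferromagnetic.
3. Every dominant phase is a nondegenerate (Hessian) maximum.
4. The dominant phases are all related by symmetries.

They verify these for the Potts model with $\Delta>\Delta_c$ when $q$ is **even**. The case of odd $q$ has remained open; see the recent account in [17]. For colourings of unrestricted graphs, NP-hardness of the decision problem covers roughly $q\le\Delta-\sqrt\Delta$ [5].

**Algorithms for more spins.** To our knowledge, every condition known for general graphs with $q\ge3$, such as Dobrushin's condition [11], misses $\Delta_c$ by a constant factor. For colourings the best bound is $q\ge(1+1/e+o(1))\Delta$, due to Yang [18]. Results approaching the threshold have needed structural assumptions. For example, Chen, Liu, Mani and Moitra [4] assume large girth. Chen and Liu [3] reach $q\ge(1+o(1))\Delta$ at girth five, and also treat the Potts model there.

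### New results

Fix $\Delta\ge3$ and let $p=\Delta/(\Delta-1)$. A *unit vector* will mean a nonnegative vector with $\|x\|_p=1$. Maximizing over unit vectors, define
$$\Lambda=\max_{x,y}x^{\mathsf T}Ay,\qquad \Lambda_{\rm sym}=\max_x x^{\mathsf T}Ax .$$
The maximizing pairs $(x,y)$ correspond to the dominant phases of [7]. Assumption 1 above is exactly the inequality $\Lambda_{\rm sym}<\Lambda$. We show that it suffices on its own.

**Theorem 1.** *Let $A$ be primitive, let $\Delta\ge3$, and suppose $\Lambda_{\rm sym}<\Lambda$. For every $g\ge3$ there is $\gamma>0$ such that it is NP-hard to approximate $Z_A(G)$ within a factor $e^{\gamma n}$ on $n$-vertex $\Delta$-regular graphs of girth at least $g$.*

The reduction is deterministic. In particular there is no FPRAS unless NP = RP.

The *Glauber dynamics* picks a uniformly random vertex and resamples its spin from its conditional law.

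**Theorem 2.** *Let $q\ge2$ and $B=e^{-\beta}\in(0,1)$, and suppose that $\theta:=\beta(\Delta/q+7/2)<1$. On every $n$-vertex graph of maximum degree at most $\Delta$, the Potts Glauber dynamics has spectral gap at least $(1-e^{\theta-1})/n$.*

**Corollary 3.** *Consider the Potts model with $q\ge3$, $0\le B<1$ and $\Delta\ge3$.*

*(a) If $\Delta>\Delta_c$, the conclusion of Theorem 1 holds.*

*(b) If $\Delta\le\Delta_c-5q$, then on all graphs of maximum degree $\Delta$ the Glauber dynamics mixes in $O((\Delta+q)n^2)$ steps, and there is an FPRAS.*

For each $q$ and $B$, at most $5q$ degrees remain undecided. The two bounds have ratio tending to one as $B\to1$, uniformly in $q$.

We do not close the remaining window, and (b) is vacuous for $B\le4/5$. For colourings, however, (a) and [3] together locate the transition at $q=(1+o(1))\Delta$ on graphs of girth at least five.

### Ideas and credit

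We use the gadget framework of [13], the bipartite double covers of [14], and the matrix norm of [7]. There are three new ingredients.

- **Section 3** shows that optimization over an arbitrary compact set of phases is hard, so the phases never have to be identified. Its first two steps adapt the idea of a core from valued constraint satisfaction [15] to compact domains.
- **Section 4** draws the gadget with probability proportional to the *square* of its partition function. This replaces small subgraph conditioning and needs no Hessian assumption.
- **Section 6** uses the Bochner method [1], as do [3, 18], but shares the diagonal terms among the edges in a way that depends on the configuration. The square-root weights there are suggested by the tree analysis in [4].

## 2. Phases

Powers of vectors are taken entrywise. By Hölder's inequality, $\Lambda=\max_x\|Ax\|_\Delta$. Let $M=M(A)$ be the compact set of unit vectors attaining this maximum. We call its elements *phases*.

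For $x\in M$, the unique unit vector $y$ with $y^{\mathsf T}Ax=\Lambda$ is
$$\bar x=(Ax/\Lambda)^{\Delta-1}.$$
Hence $\bar x\in M$, $\bar{\bar x}=x$ and $Ax=\Lambda\bar x^{\,p-1}$. The hypothesis $\Lambda_{\rm sym}<\Lambda$ says that this involution has no fixed point.

The vectors $x$ and $A^2x$ have the same support. So if $A$ is primitive, all entries of all phases are positive, and by compactness they are bounded away from zero.

The next lemma is the norm multiplicativity used in [7], with its equality case.

**Lemma 4.** *We have $\Lambda(A\otimes A')=\Lambda(A)\Lambda(A')$. The phases of $A\otimes A'$ are exactly the products $x\otimes x'$ of phases, and $\overline{x\otimes x'}=\bar x\otimes\bar x'$.*

*Proof.* Write a unit vector as a matrix $X$ with columns $X_j$. Put $V=AX$ and $\Lambda'=\Lambda(A')$. Apply the norm bound for $A'$ to each row of $V$, and then the triangle inequality in $\ell_{\Delta/p}$:
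$$\|VA'\|_\Delta^p\le\Lambda'^p\Big\|\sum_jV_j^p\Big\|_{\Delta/p}\le\Lambda'^p\sum_j\|AX_j\|_\Delta^p\le(\Lambda\Lambda')^p .$$
Products of phases attain equality.

Conversely, suppose equality holds. Then every nonzero $X_j$ is a multiple of a phase. Since $\Delta/p>1$, the vectors $AX_j$ are proportional. A phase $x$ is determined by $\bar x$, so all these phases coincide. Thus $X=x\otimes x'$, and $x'$ must also be a phase. The last assertion follows from the formula for $\bar x$. ∎

**Proof of Corollary 3(a) from Theorem 1.** The Potts matrix is primitive. Put $b=1-B$, and suppose that $x=\bar x$ is a phase. Then $\Lambda x_i^{p-1}+bx_i=\|x\|_1$ for all $i$. The left side is strictly increasing in $x_i$, so $x$ is constant.

Take $v$ with $\sum v_i=0$ and $\sum v_i^2=q$, and let $\rho=b/(q-b)$. Then $A(\mathbf 1+\varepsilon v)=(q-b)(\mathbf 1-\varepsilon\rho v)$, so
$$\frac{\|A(\mathbf 1+\varepsilon v)\|_\Delta}{\|\mathbf 1+\varepsilon v\|_p}
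=\frac{\|A\mathbf 1\|_\Delta}{\|\mathbf 1\|_p}\left(1+\frac{\varepsilon^2}{2}\Big[(\Delta-1)\rho^2-\frac1{\Delta-1}\Big]+O(\varepsilon^3)\right).$$
The bracket is positive exactly when $\Delta b>q$. This contradicts the maximality of $x$. Hence $\Lambda_{\rm sym}<\Lambda$. ∎

In Sections 3–5 we assume the hypotheses of Theorem 1. Define a cost on $M\times M$ by
$$e^{-c(x,y)}=\Lambda^{-2}\,(x^{\mathsf T}A\bar y)\,(\bar x^{\mathsf T}Ay).\tag{1}$$
It has the following properties.

- **(C1)** $c(x,y)=c(y,x)=c(\bar x,\bar y)\ge0$, with equality to zero exactly when $x=y$.
- **(C2)** $c(x,y)$ and $c(x,\bar y)$ are bounded by a constant $c_{\max}$ and are $L$-Lipschitz in each argument for the $\ell_1$ distance. Indeed, they extend smoothly to a neighbourhood of $M\times M$.
- **(C3)** Every matrix $(e^{-c(x_i,x_j)})_{i,j}$ has rank at most $q^2$. Indeed, (1) is a multiple of $\langle x\otimes\bar x,\ A\bar y\otimes Ay\rangle$.

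## 3. Optimizing over phases is hard

A *form* is a finite sum of terms $c(z_i,z_j)$ and $c(z_i,\bar z_j)$, with repetitions allowed. For a form $I$, write $m$ for its number of terms. Write $\operatorname{val}_D(I)$ for its minimum when all variables range over $D\subseteq M$. Call $D$ *invariant* if it is nonempty, closed, and preserved by $x\mapsto\bar x$.

**Proposition 5.** *For every invariant $S\subseteq M$ there are $\eta>0$ and $d_*$ such that approximating $\operatorname{val}_S(I)$ within additive error $\eta m$ is NP-hard, even if every variable occurs at most $d_*$ times.*

We use two standard facts.

- For some $\eta_0>0$, approximating the maximum cut of an $m$-edge graph within $\eta_0m$ is NP-hard [8].
- There is a constant $d_0$ such that, on any number of vertices, one can construct in polynomial time a multigraph of maximum degree at most $d_0$ in which every set $T$ of at most half the vertices has at least $|T|$ outgoing edges. We use these expanders as in [10].

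*Proof.* Call an estimation problem *reducible* if the following holds for every $\eta>0$. There are $\eta'>0$ and a polynomial-time algorithm that solves the problem with error $\eta$ per term, given any oracle for $\operatorname{val}_S$ with error $\eta'$ per term. The algorithm may contain finitely many fixed forms and rational approximations to real constants.

Steps 1–5 show that Max-Cut is reducible. Step 6 bounds the number of occurrences.

**Step 1: a minimal domain.** Call an invariant set $D\subseteq S$ *good* if $\operatorname{val}_D$ is reducible. The set $S$ is good.

The intersection $D_\infty$ of a chain of good sets is invariant. By compactness, for each $\delta>0$ some member $D'$ of the chain lies in the $\delta$-neighbourhood of $D_\infty$. Then $|\operatorname{val}_{D'}-\operatorname{val}_{D_\infty}|\le2L\delta m$, so $D_\infty$ is good.

By Zorn's lemma there is a minimal good set. Fix one and call it $D$.

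**Step 2: constants.** *Minimization over $D$ remains reducible if the terms may also involve a fixed finite set of constants from $D$.*

Enumerate all forms $F(z;y)$ with finitely many parameters among $z_1,z_2,\dots$ and finitely many auxiliary variables $y$. In the $s$-th form, replace the auxiliary variables by distinct coordinates $z_i$ that have appeared neither earlier nor among its parameters. Call the result $F_s$.

Put $Y_0=D^{\mathbb N}$, and let $Y_s$ be the set of minimizers of $F_s$ on $Y_{s-1}$. These sets are nested, compact and nonempty. Let $Y$ be their intersection. Membership in $Y_{s-1}$ does not restrict the coordinates introduced at stage $s$. Therefore every form $F(z;y)$ has the following property:

> (∗) For $z\in Y$, the minimum of $F(z;y)$ over $y$ with entries in $D$ is attained at coordinates of $z$, and its value is the same for all $z\in Y$.

Fix $a\in Y$, and let $C$ be the closure of $\{a_1,a_2,\dots\}$. Applying (∗) to $c(y,\bar z_j)$ shows that $C$ is invariant. Applying it to forms without parameters gives $\operatorname{val}_C=\operatorname{val}_D$. So $C$ is good, and $C=D$ by minimality. By (C2), it now suffices to simulate the constants $a_1,\dots,a_r$ for fixed $r$.

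Let $U\subseteq Y_0$ be the open set of sequences whose first $r$ coordinates are each at distance less than $\delta$ from those of a single point of $Y$. We claim that some form $P$ has all its minimizers on $Y_0$ in $U$.

By compactness, $Y_s\subseteq U$ for some $s\ge1$. Start with $P_s=F_s$. Suppose that all minimizers of $P_{t+1}$ on $Y_t$ lie in $U$. As $R\to\infty$, every limit point of minimizers of $RF_t+P_{t+1}$ on $Y_{t-1}$ minimizes $P_{t+1}$ on $Y_t$. So for a large integer $R$, all minimizers of $P_t=RF_t+P_{t+1}$ on $Y_{t-1}$ lie in $U$. Taking $P=P_1$ proves the claim.

Choose an integer $R$ with $R(P-\min P)\ge c_{\max}$ outside $U$. Given an instance $I(a_1,\dots,a_r;y)$, put $V(z)=\min_yI(z_1,\dots,z_r;y)$. By (∗) and (C2), we have $|V(z)-V(a)|\le2L\delta m$ on $U$. Also $0\le V\le c_{\max}m$. Hence
$$\big|\operatorname{val}_D\big(I(z;y)+RmP(z)\big)-Rm\min P-V(a)\big|\le2L\delta m .$$
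The new form has $O(m)$ terms and no constants, which proves Step 2.

**Step 3: restriction.** Call $h:D\to\mathbb R$ *definable* if $h(x)=\min_yF(x;y)$ for a form $F$ with constants from $D$, where $y$ has entries in $D$. Let $D_h$ be the set of minimizers of $h$. *Then $\operatorname{val}_{D_h}$ is reducible.*

The function $h$ is continuous. Choose an integer $R$ with $R(h-\min h)\ge c_{\max}$ at all points at distance at least $\delta$ from $D_h$. For each occurrence of a variable $z$ in $I$, add $R$ copies of $F(z;y)$ with fresh auxiliary variables.

The new minimum, less $2Rm\min h$, is at most $\operatorname{val}_{D_h}(I)$. It is also at least $\operatorname{val}_{D_h}(I)-2L\delta m$. To see this, move every variable to a nearest point of $D_h$. Each term either changes by at most $2L\delta$ or is paid for by one of its own penalties. Step 2 now applies.

**Step 4: $c$ is a metric on $D$.** If $f$ is definable, so is $h(x)=f(x)+f(\bar x)$. The set $D_h$ is invariant, hence good by Step 3, hence equal to $D$. Thus
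$$f(x)+f(\bar x)\ \text{ is constant on }D\text{ for every definable }f.\tag{2}$$

Taking $f=c(\cdot,a)$ for $a\in D$ gives $c(x,a)+c(\bar x,a)=c(\bar a,a)$. The left side is symmetric in $x$ and $a$ by (C1). So there is a constant $\kappa$ with
$$c(x,a)+c(\bar x,a)=\kappa\qquad(x,a\in D).\tag{3}$$

Next take $f(x)=\min_{y\in D}[c(x,y)+c(y,a)]$. Then $f\le c(\cdot,a)$ and $f(a)=0$, and $f(\bar a)=\kappa$ by (3). By (2) and (3),
$$f(x)+f(\bar x)=\kappa=c(x,a)+c(\bar x,a).$$
Hence $f=c(\cdot,a)$. This is the triangle inequality.

**Step 5: Max-Cut.** We claim that there are distinct $a,a'\in D$ such that
$$c(a,x)+c(x,a')>c(a,a')\quad\text{for all }x\in D\setminus\{a,a'\}.$$
Suppose not. The involution has no fixed point, so $D$ has two distinct points. Repeatedly inserting intermediate points gives arbitrarily long sequences $x_0,\dots,x_N$ with $c(x_i,x_j)=|t_i-t_j|$, where $t_0<\dots<t_N$. But
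$$\det\big(e^{-|t_i-t_j|}\big)_{i,j}=\prod_{i=1}^N\big(1-e^{-2(t_i-t_{i-1})}\big)\ne0,$$
which contradicts (C3).

For such a pair, $h=c(\cdot,a)+c(\cdot,a')$ has $D_h=\{a,a'\}$. Given a graph with $m$ edges, let $I=\sum_{uv\in E}c(z_u,\bar z_v)$. By (3),
$$\operatorname{val}_{\{a,a'\}}(I)=\kappa m-c(a,a')\cdot\operatorname{maxcut}.$$
By Step 3, Max-Cut is reducible. So approximating $\operatorname{val}_S$ within $\eta_1m$ is NP-hard for some $\eta_1>0$.

**Step 6: bounded occurrence.** Give every occurrence of a variable its own copy, and put an expander on the copies of each variable. Add $R$ terms $c(z_i,z_j)$ for each expander edge. The new form $I'$ has at most $(1+Rd_0)m$ terms, and each variable occurs at most $1+Rd_0$ times. Clearly $\operatorname{val}_S(I')\le\operatorname{val}_S(I)$.

Conversely, take an assignment for $I'$. Let $z^*$ be a coordinatewise median of the copies of one variable. Expansion, applied to the level sets of each coordinate, gives
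$$\sum_i\|z_i-z^*\|_1\le\sum_{ij}\|z_i-z_j\|_1,$$
where the right side runs over expander edges. Replace all copies by the one nearest to $z^*$. This raises the original terms by at most $2L\sum_{ij}\|z_i-z_j\|_1$.

By compactness and (C1), we have $\|x-y\|_1\le\delta+C_\delta c(x,y)$ on $S$. For $R\ge2LC_\delta$ it follows that $\operatorname{val}_S(I)\le\operatorname{val}_S(I')+2Ld_0\delta m$. Taking $2Ld_0\delta\le\eta_1/2$ completes the proof. ∎

## 4. Gadgets

A *$k$-port graph* is a simple graph $H$ of girth at least $g$ with distinguished vertices $1,\dots,k$, called ports. The ports have degree $\Delta-1$ and pairwise distance at least $g$. All other vertices have degree $\Delta$.

The double cover $\tilde H$ has vertices $v^+,v^-$ for each $v$, and edges $u^+v^-$ and $u^-v^+$ for each edge $uv$. It has girth at least $g$. Its $2k$ ports $i^\pm$ are at pairwise distance at least $g$. For $i^+$ and $i^-$ this holds because an odd closed walk contains a cycle.

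For $\tau=(\tau_i^+,\tau_i^-)_{i\le k}$, let $Z_H(\tau)$ be the partition function of $\tilde H$ with port spins $\tau$. For $x\in M$ put
$$x^\tau=\prod_{i\le k}x(\tau_i^+)\,\bar x(\tau_i^-).$$

**Proposition 6.** *There is a probability measure $\pi$ on $M$, invariant under $x\mapsto\bar x$, with the following property. For every even $k$ there are a $k$-port graph $H_k$ and $\zeta_k>0$ such that, for all $\tau$,*
$$\frac{\zeta_k}2\int x^\tau\,d\pi(x)\le Z_{H_k}(\tau)\le2\zeta_k\int x^\tau\,d\pi(x).$$

### Two copies on a random graph

The system $A$ on $\tilde H$ is the system $\tilde A_{(i,j),(i',j')}=A_{ij'}A_{ji'}$ on $H$. Two independent copies of it form the system $K=\tilde A\otimes\tilde A$, with alphabet $\Sigma=[q]^4$. Since $K^2=(A^2)^{\otimes4}$, the matrix $K$ is primitive.

We have $K=A^{\otimes4}J$, where $J$ exchanges tensor factors $1,2$ and tensor factors $3,4$. By Lemma 4, every unit vector $X$ satisfies $X^{\mathsf T}KX\le\Lambda^4$. Equality holds exactly when $X$ is a phase of $A^{\otimes4}$ with $JX=\bar X$, that is, on
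$$\mathcal X=\{x\otimes\bar x\otimes y\otimes\bar y:\ x,y\in M\}.$$
On this set $KX=\Lambda^4X^{p-1}$.

Fix an even $k$, and let $n\to\infty$ through even integers. Give vertices $1,\dots,k$ each $\Delta-1$ half-edges, and give vertices $k+1,\dots,n$ each $\Delta$ half-edges. A perfect matching of these $h=\Delta n-k$ half-edges defines a multigraph $H$.

Choose the matching and $\sigma\in\Sigma^n$ **jointly**, with probability proportional to $\prod_{uv\in E(H)}K_{\sigma_u\sigma_v}$. Let $a_s$ be the number of vertices with spin $s$, and put $X_a=(a/n)^{1/p}$. For a nonnegative vector $X$, write $\hat X=X/\|X\|_1$.

**Lemma 7.** *As $n\to\infty$:*

1. *The distance from $X_a$ to $\mathcal X$ tends to zero in probability.*
2. *Up to total variation error $o(1)$ in the joint law with $a$, the spins $\sigma_1,\dots,\sigma_k$ are conditionally independent given $a$, each with law $\hat X_a$.*
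3. *The probability that $H$ is a $k$-port graph stays bounded away from zero.*

*Proof.* Let $\omega=(\sigma_1,\dots,\sigma_k)$, and let $t_s$ count the entries of $\omega$ equal to $s$. Let $N_{ss'}$ count the half-edges at spin $s$ whose partner is at spin $s'$. The matrix $N$ is symmetric, has even diagonal, is supported on the support of $K$, and has row sums $\Delta a-t$. The total weight of a triple $(\omega,a,N)$ is
$$W(\omega,a,N)=(n-k)!\prod_s\frac{(\Delta a_s-t_s)!}{(a_s-t_s)!}\ \prod_{s<s'}\frac{K_{ss'}^{N_{ss'}}}{N_{ss'}!}\ \prod_s\frac{(K_{ss}/2)^{N_{ss}/2}}{(N_{ss}/2)!}.\tag{4}$$

We will need to adjust row sums. Every integer vector $e$ with even sum is the row-sum vector of a symmetric integer matrix $R(e)$ with even diagonal, supported on the support of $K$. Indeed, primitivity gives a walk of odd length between any $s$ and $s'$. Giving its edges alternating signs realizes $e_s+e_{s'}$, and these vectors generate all integer vectors of even sum.

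*Part 1.* Put $\nu=N/h$, let $\alpha$ be its marginal, and let $\mathcal H$ denote entropy. Stirling's formula gives $\log W=C_n+n\Psi(\nu)+O(\log n)$ uniformly, where $C_n$ does not depend on the triple and
$$\Psi(\nu)=\frac\Delta2\Big[\mathcal H(\nu)+\sum_{s,s'}\nu_{ss'}\log K_{ss'}\Big]-(\Delta-1)\mathcal H(\alpha).$$
With $X=\alpha^{1/p}$ and $\nu^X_{ss'}=X_sK_{ss'}X_{s'}/(X^{\mathsf T}KX)$, this is
$$\Psi(\nu)=\frac\Delta2\Big[\log (X^{\mathsf T}KX)-D_{\rm KL}(\nu\,\|\,\nu^X)\Big].$$
For $X\in\mathcal X$, the marginal of $\nu^X$ is $X^p$. So the maximizers of $\Psi$ are exactly the matrices $\nu^X$ with $X\in\mathcal X$.

Such a maximizer is within $O(1/n)$ of a feasible $\nu$. To see this, round $nX^p$ to obtain $a$, round $h\nu^X$ to even entries, and correct the row sums with a bounded matrix $R(e)$.

There are only polynomially many triples. Hence, for some $\varepsilon_n\to0$, with probability $1-o(1)$ the matrix $\nu$ is within $\varepsilon_n$ of a maximizer. Call such triples *typical*. This proves Part 1. Uniformly over typical triples, we also have $a_s=\Theta(n)$ and
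$$N_{ss'}=(1+o(1))\,h\Lambda^{-4}X_a(s)K_{ss'}X_a(s').\tag{5}$$

*Part 2.* Let $(\omega,a,N)$ be typical, and let $\omega'\in\Sigma^k$ have counts $t'$. Put $R=R(t-t')$. For large $n$ the triple $(\omega',a,N+R)$ is feasible. Since $\sum_s(t_s-t'_s)=0$, equations (4) and (5) give
$$\frac{W(\omega',a,N+R)}{W(\omega,a,N)}
=(1+o(1))\prod_{s,s':\,K_{ss'}>0}\Big(\frac{K_{ss'}}{N_{ss'}}\Big)^{R_{ss'}/2}
=(1+o(1))\prod_{i\le k}\frac{X_a(\omega_i')}{X_a(\omega_i)} .$$
The map $N\mapsto N+R$ is injective. Summing over typical $N$ and over all $\omega'$ gives
$$\Pr(a)\prod_{i\le k}\hat X_a(\omega_i)\ge(1-o(1))\Pr(\omega,a,\text{typical}).$$
The left side is a probability distribution on pairs $(\omega,a)$. The right side has total mass $1-o(1)$. This proves Part 2.

*Part 3.* Condition on $\sigma$ and on the spin at the partner of each half-edge, and assume the triple is typical. The matching is now uniform among the compatible ones. It consists of independent uniform matchings, one for each edge type $\{s,s'\}$ with $K_{ss'}>0$. Each has $\Theta(n)$ edges.

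Call a cycle *short* if its length is less than $g$, counting loops and double edges. Any $\ell\le g$ prescribed pairs of half-edges are matched with probability $O(n^{-\ell})$. So the expected number of short cycles is $O(1)$, and the probability that two ports are at distance less than $g$ is $O(1/n)$.

Let $\Omega_j$ be the set of compatible matchings with exactly $j$ short cycles. For some constant $j_0$, at least half of the compatible matchings have $j\le j_0$. We finish with a standard switching argument.

For a matching in $\Omega_j$ with $1\le j\le j_0$, pick an edge $e$ on a short cycle. There are $\Theta(n)$ edges $f$ of the same type that lie on no short cycle and are at distance at least $g$ from $e$. Exchange partners between $e$ and $f$, preserving the type.

This destroys a short cycle and creates none. Indeed, a new short cycle would give either a short path from $e$ to $f$ or a short cycle through $f$ in the old graph. Moreover, the two new edges are at distance less than $g$ from each other. So each resulting matching arises in only $O(n)$ ways.

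Thus $|\Omega_j|\le C\sum_{i<j}|\Omega_i|$ for a constant $C$. It follows that $\Omega_0$ has probability at least $\frac12(1+C)^{-j_0}$. ∎

### Proof of Proposition 6

Write $\sigma=(\sigma^1,\sigma^2)$. Given $H$, these are independent samples from the Gibbs measure $\mu_H$ of $\tilde H$. Let $\tau^j$ be the port spins of $\sigma^j$.

Let $\alpha_j$ be the empirical spin distribution of $\sigma^j$ on the vertices $v^+$. Let $x_j$ be a point of $M$ nearest to $\alpha_j^{1/p}$, with ties broken by a fixed rule. Then $x_1$ and $x_2$ are functions of $a$. By Lemma 7(1), in probability,
$$X_a-x_1\otimes\bar x_1\otimes x_2\otimes\bar x_2\to0 .$$

Put $Q_x(\tau)=x^\tau/(\|x\|_1\|\bar x\|_1)^k$. Lemma 7(2) gives, for each $\tau$,
$$\mathbb E\Big[\big(\mathbf 1_{\tau^1=\tau}-Q_{x_1}(\tau)\big)\big(\mathbf 1_{\tau^2=\tau}-Q_{x_2}(\tau)\big)\Big]\to0 .$$
Let $\pi_H$ be the law of $x_1$ given $H$. By conditional independence, the same expectation equals
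$$\mathbb E\Big[\Big(\mu_H(\tau)-\int Q_x(\tau)\,d\pi_H(x)\Big)^2\Big].$$

For fixed $k$, the numbers $Q_x(\tau)$ are bounded away from zero. By Lemma 7(3), there is therefore a $k$-port graph $H'_k$ with
$$Z_{H'_k}(\tau)=(1\pm1/k)\,\zeta'_k\int x^\tau\,d\pi_k(x)\qquad\text{for all }\tau.\tag{6}$$
Here the normalization of $Q_x$ has been absorbed into a probability measure $\pi_k$ and a constant $\zeta'_k>0$.

Exchanging the two sides is an automorphism of the double cover. So (6) also holds for the image of $\pi_k$ under $x\mapsto\bar x$. After averaging, we may assume that $\pi_k$ is invariant.

It remains to make the measure independent of $k$. Choose a subsequence along which $\pi_\ell$ converges weakly to some $\pi$. Given $k$, take a large $\ell$ in this subsequence. Form $H_k$ by adding to $H'_\ell$ a perfect matching on the ports $k+1,\dots,\ell$. Since the ports were far apart, $H_k$ is a $k$-port graph.

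Sum (6) over the spins of the matched ports, including the weights of the new edges. Each matched pair contributes $(x^{\mathsf T}A\bar x)^2=\Lambda^2$, which does not depend on $x$. Thus
$$Z_{H_k}(\tau)=(1\pm1/\ell)\,\zeta'_\ell\,\Lambda^{\ell-k}\int x^\tau\,d\pi_\ell(x).$$
For each of the finitely many $\tau$, the integral converges to $\int x^\tau d\pi>0$. Taking $\ell$ large proves the proposition. ∎

## 5. Proof of Theorem 1

Let $\pi$ be given by Proposition 6, and let $S$ be its support. This is an invariant set. Take $\eta$ and $d_*$ from Proposition 5.

Let $I$ be a form with $m$ terms and $N\le2m$ variables, in which $z_v$ occurs $d_v\le d_*$ times. Let $s$ be a large even constant. For each variable $z_v$, take a copy of $\tilde H_{sd_v}$, and assign $s$ of its port indices to each occurrence of $z_v$.

For each term, pair the indices assigned to its two occurrences. For each such pair $(i,j)$:

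- if the term is $c(z_u,z_v)$, add the edges $i^+j^-$ and $i^-j^+$;
- if the term is $c(z_u,\bar z_v)$, add the edges $i^+j^+$ and $i^-j^-$.

The new edges form a perfect matching of the ports. So the resulting graph $G$ is $\Delta$-regular and has girth at least $g$. Only $d_*$ fixed gadgets are used. Hence $G$ can be built in polynomial time and has $n\le C_sm$ vertices, for a constant $C_s$.

Apply Proposition 6 to every gadget and sum over the port spins. By (1), each pair of indices contributes $\Lambda^2e^{-T}$, where $T$ is the value of its term. With $C_I=\Lambda^{2sm}\prod_v\zeta_{sd_v}$, we obtain
$$2^{-N}\le\frac{Z_A(G)}{C_I\int e^{-sI(z)}\,d\pi^{\otimes N}(z)}\le2^N .$$

Put $\delta=\eta/(8L)$. By compactness there is $\rho>0$ such that every ball of radius $\delta$ centred in $S$ has $\pi$-measure at least $\rho$. This $\rho$ does not depend on $s$. For the lower bound below, restrict the integral to the balls around an optimal assignment:
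$$\rho^Ne^{-s(\operatorname{val}_S(I)+\eta m/4)}\le\int e^{-sI}\,d\pi^{\otimes N}\le e^{-s\operatorname{val}_S(I)} .$$

If $\hat Z$ is within a factor $e^{\gamma n}$ of $Z_A(G)$, it follows that
$$\Big|\frac1s\log\frac{C_I}{\hat Z}-\operatorname{val}_S(I)\Big|\le\Big(\frac\eta4+\frac{2\log(2/\rho)}s+\frac{\gamma C_s}s\Big)m .$$
Choose $s$, and then $\gamma$, so that the right side is at most $3\eta m/4$. Fixed rational approximations to $\log\Lambda$ and to the numbers $\log\zeta_{sd}$ give $s^{-1}\log C_I$ within $\eta m/4$. We have approximated $\operatorname{val}_S(I)$ within $\eta m$, which is NP-hard. ∎

## 6. Proof of Theorem 2

Let $\mu$ be the Potts measure and put $b=1-B$. Let $P_v$ be conditional expectation given all spins except $\sigma_v$. Put $Q_v=\mathrm{Id}-P_v$ and $\mathcal L=\sum_vQ_v$. The $Q_v$ are orthogonal projections on $L^2(\mu)$, and the Glauber transition operator is $\mathrm{Id}-\mathcal L/n$.

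Set $\alpha=\frac12e^{\theta-1}<\frac12$. We will prove that
$$\|\mathcal Lf\|^2\ge(1-2\alpha)\langle f,\mathcal Lf\rangle\qquad\text{for all }f.\tag{7}$$
Applied to eigenfunctions, this shows that every nonzero eigenvalue of $\mathcal L$ is at least $1-2\alpha$. The chain is irreducible, so the theorem follows.

### Reduction to one edge

Let $n_u(\sigma)$ be the number of neighbours of $u$ with the same colour as $u$. For an edge $uv$, define
$$w_{uv}(\sigma)=\begin{cases}\alpha/\Delta,&\sigma_u\ne\sigma_v,\\ \alpha/\Delta+\alpha/n_u(\sigma),&\sigma_u=\sigma_v.\end{cases}$$
Then $\sum_{v\sim u}w_{uv}\le2\alpha$ in every configuration. We claim that every edge satisfies
$$-2\langle Q_uf,Q_vf\rangle\le\mathbb E\big[w_{uv}(Q_uf)^2+w_{vu}(Q_vf)^2\big].\tag{8}$$

For nonadjacent $u,v$, the projections $Q_u$ and $Q_v$ commute, so $\langle Q_uf,Q_vf\rangle\ge0$. Thus (8) gives
$$\|\mathcal Lf\|^2\ge\sum_u\|Q_uf\|^2+2\sum_{uv\in E}\langle Q_uf,Q_vf\rangle\ge(1-2\alpha)\sum_u\|Q_uf\|^2,$$
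which is (7).

To prove (8), condition on all spins other than $\sigma_u,\sigma_v$. Expectations below are conditional. Let $k_a$ count the neighbours of $u$, other than $v$, with colour $a$. Put $r_a=B^{k_a}/\sum_eB^{k_e}$, and define $s_a$ in the same way for $v$. The law of $(\sigma_u,\sigma_v)$ is
$$\Pr(a,a')=z^{-1}r_as_{a'}(1-b\mathbf 1_{a=a'}),$$
where $z$ is the normalizing constant.

Subtract a constant so that $\mathbb Ef=0$. Define
$$\phi=\mathbb E[f\mid\sigma_u],\qquad\psi=\mathbb E[f\mid\sigma_v],\qquad F=Q_uf=f-\psi,\qquad F'=Q_vf=f-\phi .$$
Write $w=w_{uv}$ and $w'=w_{vu}$. It suffices to prove
$$2\,\mathbb E[\phi\psi]\le\mathbb E\Big[\frac{w}{1+w}\phi^2+\frac{w'}{1+w'}\psi^2\Big].\tag{9}$$
Indeed, $F-F'=\phi-\psi$ and $\mathbb E[\psi F]=\mathbb E[\phi F']=0$. Therefore
$$2\,\mathbb E(F-F')^2=2\,\mathbb E[\phi F+\psi F']\le\mathbb E\big[(1+w)F^2+(1+w')F'^2\big]+\mathbb E\Big[\frac{\phi^2}{1+w}+\frac{\psi^2}{1+w'}\Big].$$
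By (9), the last expectation is at most $\mathbb E(\phi-\psi)^2=\mathbb E(F-F')^2$. Rearranging gives (8).

### The left side of (9)

Write $\phi_a,\psi_a$ for the values at colour $a$, and put
$$U=\sum_ar_a\sqrt{r_as_a}\,\phi_a^2,\qquad U'=\sum_as_a\sqrt{r_as_a}\,\psi_a^2 .$$
Since $\mathbb E\phi=0$, we have $\sum_ar_a\phi_a=b\sum_ar_as_a\phi_a$. The analogous identity holds for $\psi$. Hence
$$z\,\mathbb E[\phi\psi]=b^2\Big(\sum_ar_as_a\phi_a\Big)\Big(\sum_ar_as_a\psi_a\Big)-b\sum_ar_as_a\phi_a\psi_a .$$

By Cauchy–Schwarz, the last sum has absolute value at most $\sqrt{UU'}$. Also
$$\Big(\sum_ar_as_a\phi_a\Big)^2\le U\sum_ar_a^{1/2}s_a^{3/2}\le U,$$
and likewise for $\psi$. Since $b\le\beta$, we obtain
$$2z\,\mathbb E[\phi\psi]\le b(1+b)(U+U')\le\beta e^\beta(U+U').\tag{10}$$

### The right side of (9)

Put $w_0=\alpha/\Delta$. Then $w_0/(1+w_0)\ge\alpha/(\Delta+1)$.

If $\sigma_u=\sigma_v=a$, then $n_u=k_a+1\le\Delta$. In that case $w_0\le1/(2n_u)$ and $w\le1/n_u$, so
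$$\frac w{1+w}-\frac{w_0}{1+w_0}=\frac{\alpha}{n_u(1+w)(1+w_0)}\ge\frac\alpha{n_u+2}=\frac\alpha{k_a+3}.$$
Every edge weight is at least $B$. Using the arithmetic–geometric mean inequality in the second step,
$$z\,\mathbb E\Big[\frac w{1+w}\phi^2\Big]\ge\alpha B\sum_ar_a\phi_a^2\Big(\frac1{\Delta+1}+\frac{s_a}{k_a+3}\Big)\ge2\alpha B\sum_a\frac{r_a\sqrt{r_as_a}\,\phi_a^2}{\sqrt{(\Delta+1)(k_a+3)r_a}} .$$

Since $\sum_ek_e\le\Delta-1$, Jensen's inequality gives $qr_a\le e^{-\beta k_a+\beta(\Delta-1)/q}$. Apply $y\le e^{y-1}$ to $y=\beta(\Delta+1)/q$ and to $y=\beta(k_a+3)$. Multiplying these three inequalities cancels $k_a$:
$$\beta^2(\Delta+1)(k_a+3)\,r_a\le e^{2\beta\Delta/q+3\beta-2}.$$
Recall that $2\alpha=e^{\beta\Delta/q+7\beta/2-1}$. We conclude that
$$z\,\mathbb E\Big[\frac w{1+w}\phi^2\Big]\ge2\alpha\,\beta\,e^{1-\beta\Delta/q-5\beta/2}\,U=\beta e^\beta U .$$
The same bound holds for $w'$, $\psi$ and $U'$. Together with (10), this proves (9), and hence Theorem 2. ∎

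**Proof of Corollary 3(b).** The hypothesis says that $b\le q/(\Delta+5q)$. Hence $\beta\le b/(1-b)\le q/(\Delta+4q)$, and
$$\theta\le1-\frac{q}{2(\Delta+4q)} .$$
By Theorem 2 the spectral gap is at least $q/(3(\Delta+4q)n)$. Also
$$\log(1/\mu_{\min})\le n\log q+\beta\Delta n/2=O(qn).$$
The transition operator is positive semidefinite. The standard bound $t_{\rm mix}(\varepsilon)\le\lceil{\rm gap}^{-1}\log(1/(\varepsilon\mu_{\min}))\rceil$ [9, Chapter 12] gives the stated mixing time.

For counting, delete the edges one at a time. Each ratio $Z(G)/Z(G-uv)$ is the expectation of $1-b\mathbf 1_{\sigma_u=\sigma_v}\in[4/5,1]$ under the Potts measure of $G-uv$. That graph again has maximum degree at most $\Delta$. Estimating each ratio by sampling, to relative error $O(\varepsilon/|E|)$, gives an FPRAS. ∎
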